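\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bh}{\mathbf h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Nonlinear polynomials in Sturmian numbers are normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Sturmian number is an irrational number whose base-$b$ expansion has as few blocks of each length as possible. We prove that every rational polynomial of degree at least two in a Sturmian number is normal in base $b$, with no condition on the slope or the intercept. In particular, the square and all higher powers of the rabbit constant are normal in base $2$. The result extends to codings of irrational rotations by finitely many arcs, and to products of Sturmian numbers with a common slope. The proof is elementary. It also gives the transcendence theorem of Ferenczi and Mauduit without any result of Roth type.
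\end{abstract}

\maketitle

\section{Introduction}

A real number is \emph{normal in base $b$} if, for every $k$, each block of $k$ digits occurs in its base-$b$ expansion with frequency $b^{-k}$. Almost all numbers are normal \cite{Borel}, but the standard individual examples were built for the purpose. They are concatenations, such as Champernowne's number \cite{Champ}, or lacunary sums of rationals with long periods \cite{Stoneham,BC}. It is a long-standing problem to prove the normality of constants that were defined for other reasons (see \cite{Bugeaud}). A guiding expectation is that nonlinear algebraic operations mix digits. The conjectured normality of $\sqrt2$ is its best known instance.

Addition has no such effect: it follows from the work of Rauzy \cite{Rauzy} that a sum of \emph{deterministic} numbers, that is, numbers whose digits have zero entropy, is deterministic. Bergelson and Downarowicz \cite{BD} constructed deterministic numbers whose products and squares are not deterministic. Normality of nonlinear images is known for almost every point with respect to various fractal measures \cite{HS,BB}. The result closest to ours is due to Manai \cite{ManaiMix}. He takes independent random binary digits, the $n$th having variance at least $n^{-(m-1)/m}$ times a suitable power of $\log n$, and shows that a polynomial of degree $m\ge2$ in the resulting number is almost surely normal in every base. Such theorems draw on the randomness of the digits, and they do not apply to any prescribed number.

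In this paper we solve the digit mixing problem, for polynomial maps and in the given base, for every number whose expansion has minimal complexity.

\subsection{The Normality Theorem}

The expansion of an irrational number contains at least $k+1$ distinct blocks of length $k$. If equality holds for all $k$, the number is called \emph{Sturmian in base $b$}. By a theorem of Morse and Hedlund (see \cite[Chapter 2]{Lothaire}), its digit sequence is then, after renaming the two digits that occur,
\begin{equation}\label{eq:sturm}
\lfloor (n+1)\theta+\rho\rfloor-\lfloor n\theta+\rho\rfloor \qquad (n\ge0),
\end{equation}
or the same sequence with ceilings, which differs from it in at most two terms. Here the \emph{slope} $\theta\in(0,1)$ is irrational and the \emph{intercept} $\rho$ is real. These numbers have been studied since B\"ohmer \cite{Bohmer}. They are transcendental \cite{FM}, and their continued fractions are known explicitly \cite{Davison,BL}.

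\begin{theorem}[Normality Theorem]\label{thm:main}
Let $\xi$ be a Sturmian number in base $b$, and let $P\in\Q[Y]$ have degree at least $2$. Then $P(\xi)$ is normal in base $b$.
\end{theorem}

Thus a single squaring turns the smallest possible block complexity into the largest one, with the correct frequencies. We add three remarks.

\begin{itemize}
\item The slope may be a Liouville number, in which case the digits of $\xi$ are periodic over extremely long ranges. To our knowledge, the conclusion was not previously known for any Sturmian number and any polynomial.

\item By Weyl's criterion, the sequence $(b^N\xi^2,b^N\xi^3,\dots,b^N\xi^m)_{N\ge1}$ is uniformly distributed modulo $\Z^{m-1}$. The expansions of the successive powers are therefore statistically independent.

\item Every nonconstant rational polynomial in $\xi^2$ is normal in base $b$. Section \ref{sec:comments} relates this to a problem of Manai \cite{ManaiT}.
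\end{itemize}

\subsection{Codings of rotations and products}

Theorem \ref{thm:main} is a case of a more general criterion. Fix an irrational number $\theta$ and let $\T=\R/\Z$. By a \emph{step function} we mean a right-continuous map $\phi\colon\T\to\Q$ that is locally constant outside a finite set. Its jump at $\alpha$ is $\partial\phi(\alpha)=\phi(\alpha)-\phi(\alpha^-)$. Put
\[
f_\phi(z)=\sum_{n\ge0}\phi(n\theta)z^n,\qquad \xi_\phi=f_\phi(1/b).
\]
Let $\cX$ be the set of group homomorphisms $\chi\colon\T\to\C^\times$ with $\chi(\theta)=1/b$. No continuity is required, and $\cX$ is nonempty because $\C^\times$ is divisible. For $\chi\in\cX$, define the finite sum
\[
\phi^\chi=\sum_{\alpha\in\T}\partial\phi(\alpha)\chi(\alpha).
\]

\begin{theorem}\label{thm:general}
Let $\phi_1,\dots,\phi_s$ be step functions. Let $P\in\Q[Y_1,\dots,Y_s]$ have total degree $m\ge2$, and let $P_m$ be its homogeneous part of degree $m$. If
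\begin{equation}\label{eq:hyp}
P_m(\phi_1^\chi,\dots,\phi_s^\chi)\ne0\quad\text{for some }\chi\in\cX,
\end{equation}
then $P(\xi_{\phi_1},\dots,\xi_{\phi_s})$ is normal in base $b$.
\end{theorem}

\begin{corollary}\label{cor:main}
The following numbers are normal in base $b$.
\begin{itemize}
\item[(a)] $P(\xi_\phi)$, whenever $\xi_\phi$ is irrational and $P\in\Q[Y]$ has degree at least $2$.
\item[(b)] Any product of two or more Sturmian numbers in base $b$ with the same slope and arbitrary intercepts.
\end{itemize}
\end{corollary}

\subsection{The method}

Write $f_\phi^m=\sum c(n)z^n$. We show that $2m-2$ finite differences, taken at suitably separated scales, turn the unbounded sequence $c(n)$ into an integer multiple of a coding of the rotation, outside a set of small density. The multiplier is an explicit multilinear form in the shifts. Van der Corput's inequality then reduces normality to an average of Fourier coefficients of one measure without atoms, and Wiener's lemma shows that this average is small.

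Several ingredients have a history. The approximation of Sturmian words by periodic words, and the fact that suitable prefixes almost commute, underlie \cite{Bohmer,Davison,BL}. Luca, Ouaknine and Worrell \cite{LOW} exploit the sparseness of the mismatches between a Sturmian word and its shifts, together with the Subspace Theorem. Reading the digits of a power from the tails of a convolution goes back at least to Knight \cite{Knight} and to Bailey, Borwein, Crandall and Pomerance \cite{BBCP}. The new steps are the identity of Section \ref{sec:identity}, the difference formula of Section \ref{sec:diff}, and the choice of shifts in Section \ref{sec:shifts}, which is uniform in the slope.

\subsection*{Outline}
Section \ref{sec:examples} illustrates the results and their limits. Section \ref{sec:prelim} collects the tools. Sections \ref{sec:identity}--\ref{sec:shifts} contain the three steps just mentioned, which are combined in Section \ref{sec:proof}. Section \ref{sec:comments} gives two consequences and some questions that remain open.

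\subsection*{Notation}
The base $b\ge2$ and the irrational number $\theta$ are fixed. We write $e(y)=e^{2\pi iy}$, and $\|y\|$ for the distance from $y$ to $\Z$. For $u\colon\Z\to\R$ and positive integers $h$ and $X$, put
\[
\Delta_hu(N)=u(N)-u(N-h),\qquad S_X(u)=\frac1X\sum_{N=1}^Xe(u(N)).
\]
A \emph{difference} of a set $\cF\subset\Z$ is a number $a'-a$ with $a,a'\in\cF$ and $a<a'$. From Section \ref{sec:identity} on, $m\ge2$ is an integer and $M=2m-2$.

\section{Examples and limits}\label{sec:examples}

\subsection*{Numbers with normal powers}
For each number below, all powers from the second on are normal in the indicated base.

\begin{itemize}
\item[(a)] In base $2$, the \emph{rabbit constant}
\[
\sum_{n\ge1}2^{-\lfloor n(1+\sqrt5)/2\rfloor}=0.7098\ldots=[0;2^0,2^1,2^1,2^2,2^3,2^5,\dots].
\]
Its binary expansion is the Fibonacci word, and the exponents in its continued fraction are the Fibonacci numbers \cite{Davison}.

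\item[(b)] In base $b$, the Hecke--Mahler values $\sum_{n\ge1}\lfloor n\theta+\rho\rfloor b^{-n}$. Summation by parts writes them as $u+v\xi$, with $u,v\in\Q$, $v\neq0$, and $\xi$ Sturmian. An example in base $10$ is $\sum_{n\ge1}\lfloor n\sqrt2\rfloor10^{-n}$.

\item[(c)] In base $10$, the sum of $10^{-n}$ over all $n\ge1$ with $\sin n>0$. It equals $\xi_\phi-1$, where $\theta=1/(2\pi)$ and $\phi$ is the indicator function of $[0,1/2)$.
\end{itemize}

\subsection*{Cases where normality fails}

\begin{itemize}
\item[(d)] Linear block complexity alone does not suffice. The number $\sum_{n\ge0}b^{-2^n}$ has linear complexity, but each of its powers has only $N^{o(1)}$ nonzero digits among the first $N$.

\item[(e)] Condition \eqref{eq:hyp} cannot be omitted. Let $\xi_{\phi_1}$ be Sturmian and let $\phi_2(y)=\phi_1(y+\theta)$, so that $\phi_2^\chi=b\phi_1^\chi$ for all $\chi$. For $P=Y_1(Y_2-bY_1)$ we get $P(\xi_{\phi_1},\xi_{\phi_2})=-b\phi_1(0)\xi_{\phi_1}$, which is not normal.
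\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Normality and exponential sums}

We use two theorems of Wall \cite{Wall}; see also \cite[Chapter 4]{Bugeaud}. Multiplication by a nonzero rational preserves normality in base $b$. Moreover, $\xi$ is normal in base $b$ if and only if $(b^N\xi)_{N\geq1}$ is uniformly distributed modulo $1$.

We also use Wiener's lemma \cite[Section I.7]{Katznelson}. If a probability measure $\nu$ on $\T$ has no atoms and $\widehat\nu(n)=\int e(ny)\,d\nu(y)$, then
\begin{equation}\label{eq:wiener}
\lim_{L\to\infty}\frac1L\sum_{|n|\le L}|\widehat\nu(n)|=0.
\end{equation}
The next lemma is van der Corput's inequality for an arbitrary set of shifts.

\begin{lemma}\label{lem:vdc}
Let $\cF\subset[0,\eps X]$ be a nonempty set of integers. For every $u\colon\Z\to\R$,
\[
|S_X(u)|^2\le\frac1{|\cF|}+6\eps+\frac2{|\cF|^2}\sum_{\substack{a,a'\in\cF\\a<a'}}|S_X(\Delta_{a'-a}u)|.
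\]
In particular, $|S_X(\Delta_hu)|\ge|S_X(u)|^2-1/|\cF|-6\eps$ for some difference $h$ of $\cF$, if $|\cF|\ge2$.
\end{lemma}

\begin{proof}
Translating $[1,X]$ by an element of $\cF$ changes the mean of a sequence of modulus $1$ by at most $2\eps$. Hence $S_X(u)$ is within $2\eps$ of
\[
S'=\frac1X\sum_{N=1}^X\frac1{|\cF|}\sum_{a\in\cF}e(u(N+a)),
\]
and $|S_X(u)|^2\le|S'|^2+4\eps$. Apply the Cauchy--Schwarz inequality in $N$ and expand the square. The diagonal gives $1/|\cF|$. For $a<a'$ we have $u(N+a')-u(N+a)=\Delta_{a'-a}u(N+a')$, and translating back by $a'$ costs at most $2\eps$ in total.
\end{proof}

\subsection{Continued fractions}

Let $(q_k)$ be the denominators of the convergents of $\theta$. For $k\geq2$ one has
\begin{equation}\label{eq:cf}
\|q_k\theta\|<\frac1{q_{k+1}},\qquad\text{and}\qquad\|h\theta\|>\frac1{2q_k}\quad\text{for }0<h<q_k.
\end{equation}
Let $K_X(\delta)$ be the largest number of integers $n\in[0,2X]$ for which $n\theta$ lies in one closed arc of $\T$ of length $\delta$. Cutting $[0,2X]$ into blocks of $q_k$ consecutive integers and using \eqref{eq:cf}, we obtain
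\begin{equation}\label{eq:count}
K_X(\delta)\le\Big(\frac{2X}{q_k}+1\Big)(2q_k\delta+1)\qquad(k\ge2).
\end{equation}

\subsection{Tails of codings}

For a step function $\psi$, put
\[
E_\psi(y)=\sum_{l\ge0}b^{-l}\psi(y+l\theta).
\]
The series converges uniformly. So $E_\psi$ is Riemann integrable and right-continuous, it has left limits, and its jumps may be computed term by term. We have $E_\psi(0)=\xi_\psi$ and
\begin{equation}\label{eq:E}
E_\psi(y+\theta)=bE_\psi(y)-b\psi(y).
\end{equation}

\begin{lemma}\label{lem:atoms}
Let $\psi$ be a step function.
\begin{itemize}
\item[(a)] If $\psi$ is integer-valued and $\psi^\chi\ne0$ for some $\chi\in\cX$, then the image of Lebesgue measure under $E_\psi\bmod1$ has no atoms.
\item[(b)] If $\psi^\chi=0$ for all $\chi\in\cX$, then $\xi_\psi$ is rational.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the finite sum $\sigma(y)=\sum_{l\in\Z}b^{-l}\partial\psi(y+l\theta)$. For each $y$,
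\begin{equation}\label{eq:jump}
\partial E_\psi(y-n\theta)=b^{-n}\sigma(y)\qquad\text{for all large }n.
\end{equation}
Let $y_1,\dots,y_k$ represent the cosets of $\Z\theta$ in $\T$ that contain a discontinuity of $\psi$. Then $\psi^\chi=\sum_i\chi(y_i)\sigma(y_i)$.

(a) Suppose that $E_\psi\equiv c\pmod1$ on a set of positive measure. This set contains two points $y$ and $y+n\theta$ with $n\ge1$, so \eqref{eq:E} gives $qc\in\Z$ for $q=b^n-1$. The set where $qE_\psi$ is an integer is thus nonempty. By \eqref{eq:E} it is stable under translation by $\theta$, hence dense, and by right-continuity it is all of $\T$. Consequently all jumps of $E_\psi$ lie in $q^{-1}\Z$. Now \eqref{eq:jump} forces $\sigma=0$, which contradicts $\psi^\chi\ne0$.

(b) Fix $\chi_0\in\cX$. The elements of $\cX$ are the products $\chi_0\omega$ with $\omega\in\operatorname{Hom}(\T/\Z\theta,\C^\times)$. The maps $\omega\mapsto\omega(y_i)$ are distinct characters of this group, so they are linearly independent. Hence $\sigma(y_i)=0$ for all $i$. By \eqref{eq:jump}, $E_\psi$ has only finitely many nonzero jumps, and they are rational. The increment of a step function along an arc is the sum of its jumps there, and by absolute convergence the same holds for $E_\psi$. Thus $E_\psi(\theta)-E_\psi(0)=(b-1)\xi_\psi-b\psi(0)$ is rational.
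\end{proof}

\section{First step: a polynomial identity}\label{sec:identity}

We work in the ring $\Z[x,r_1,\dots,r_M]$, where $M=2m-2$. For subsets $I,J$ of $\{1,\dots,M\}$, write $I<J$ if $i<j$ for all $i\in I$ and $j\in J$. Either set may be empty. Put
\[
r_I=\prod_{i\in I}r_i,\qquad W_{I,J}=r_I\prod_{j\in J}(x-r_j),
\]
and let $\cW_d$ be the $\Z$-span of the $W_{I,J}$ with $I<J$ and $|I|+|J|=d$. Later $x$ will be a series $f_\phi$ and the $r_i$ will be periodic approximations to it. The elements of $\cW_d$ will be error terms.

If $\pi$ is a set of disjoint pairs in $\{1,\dots,M\}$, let $R_\pi$ be the product of the factors $r_j-r_i$ over the pairs $\{i<j\}\in\pi$. We call $\pi$ a \emph{perfect matching} if it has $m-1$ pairs.

\begin{proposition}\label{prop:identity}
We have $x^d\in\cW_d$ for $0\le d<m$. Moreover, there is an integer linear combination $G=\sum_\pi c_\pi R_\pi$, over perfect matchings $\pi$, such that
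\[
x^m-xG\in\cW_m.
\]
Writing $G=\sum_{|I|=m-1}g_Ir_I$, one has $g_{\{m,\dots,M\}}=1$.
\end{proposition}

For $m=2$, the identity reads
\[
x^2-x(r_2-r_1)=r_1r_2+2r_1(x-r_2)+(x-r_1)(x-r_2).
\]

Given $\pi$, call an index \emph{free} if it belongs to no pair of $\pi$. Call $\pi$ \emph{admissible} if no free index lies between the two members of a pair. Fix $d\geq0$. For $0\le k\le d$, let $\cA_k$ be the $\Z$-span of the polynomials
\begin{equation}\label{eq:gen}
R_\pi\,r_I\,x^{d-k-|I|},
\end{equation}
where $\pi$ is admissible with $k$ pairs and $I$ is a set of at most $d-k$ free indices. Set $\cA_{d+1}=0$.

\begin{lemma}\label{lem:reduce}
If $0\le k\le\min(d,M-d)$, then $\cA_k\subset\cW_d+\cA_{k+1}$.
\end{lemma}

\begin{proof}
Fix an admissible $\pi$ with $k$ pairs. It has $M-2k\ge d-k$ free indices. If $i$ and $i'$ are consecutive among the free indices, then adding the pair $\{i,i'\}$ to $\pi$ gives an admissible set. So if $i\in I$ and $i'\notin I$, replacing $i$ by $i'$ changes \eqref{eq:gen} by an element of $\cA_{k+1}$. Such moves connect any two sets of free indices of the same size. The class of \eqref{eq:gen} modulo $\cA_{k+1}$ therefore depends only on $a=|I|$. Denote it by $w_a$, for $0\le a\le d-k$.

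Let $I$ consist of the first $a$ free indices, and $J$ of the next $d-k-a$. Expanding $W_{I,J}$ gives
\begin{equation}\label{eq:triangular}
R_\pi W_{I,J}\equiv\sum_{l=0}^{|J|}(-1)^l\binom{|J|}{l}w_{a+l}\pmod{\cA_{k+1}}.
\end{equation}
We claim that the left side belongs to $\cW_d$. Let $i_0=\max I$, with $i_0=0$ if $I$ is empty. By admissibility, each pair of $\pi$ lies entirely below $i_0$ or entirely above it. For each pair above $i_0$, write $r_j-r_i=(x-r_i)-(x-r_j)$. After expanding $R_\pi$, every term of $R_\pi W_{I,J}$ is, up to sign, a product of $d$ factors with distinct indices, each of the form $r_i$ with $i\le i_0$ or $x-r_j$ with $j>i_0$. This proves the claim.

The relations \eqref{eq:triangular} are triangular with diagonal entries $1$. By descending induction on $a$, every $w_a$ is the class of an element of $\cW_d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:identity}]
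Note that $x^d\in\cA_0$. If $d<m$, then $d\le M-d$, so Lemma \ref{lem:reduce} applies for $k=0,\dots,d$ and gives $x^d\in\cW_d$. If $d=m$, it applies for $k=0,\dots,m-2$ and gives $x^m\in\cW_m+\cA_{m-1}$. The group $\cA_{m-1}$ is spanned by polynomials $xR_\pi$ with $\pi$ a perfect matching. This provides $G$.

Now put $x=1$, $r_1=\dots=r_{m-1}=0$, and $r_m=\dots=r_M=1$. If $W_{I,J}$ does not vanish at this point, then $I\subset\{m,\dots,M\}$ and $J\subset\{1,\dots,m-1\}$. When $I<J$, one of the two sets must then be empty, so $|I|+|J|\le m-1$. Hence all elements of $\cW_m$ vanish at this point, and $G$ takes the value $1$ there. That value is $g_{\{m,\dots,M\}}$.
\end{proof}

\section{Second step: differences of the coefficient sequence}\label{sec:diff}

Fix $G$ as in Proposition \ref{prop:identity}. For a tuple $\bh=(h_1,\dots,h_M)$ of positive integers, let $p_i$ be the integer nearest to $h_i\theta$, and let $\delta_i=h_i\theta-p_i$. Define $\Gamma(\bh)=\delta_1\cdots\delta_M\,G(h_1/\delta_1,\dots,h_M/\delta_M)$, that is,
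\begin{equation}\label{eq:Gamma}
\Gamma(\bh)=\sum_{|I|=m-1}g_I\prod_{i\in I}h_i\prod_{i\notin I}\delta_i
=\sum_\pi c_\pi\prod_{\{i<j\}\in\pi}(h_j\delta_i-h_i\delta_j).
\end{equation}
This is an integer, because $h_j\delta_i-h_i\delta_j=h_ip_j-h_jp_i$.

Let $\phi_1,\dots,\phi_s$ be step functions, and let $P\in\Q[Y_1,\dots,Y_s]$ have degree $m$. Put
\begin{equation}\label{eq:F}
F=P(f_{\phi_1},\dots,f_{\phi_s})=\sum_{n\ge0}c(n)z^n,\qquad
F\cdot\prod_{i=1}^M(1-z^{h_i})=\sum_{n\ge0}c_\bh(n)z^n.
\end{equation}
Let $\Sigma\subset\T$ consist of $0$ and the discontinuities of the $\phi_i$, and let $\Sigma_m$ be the set of sums of $m$ elements of $\Sigma$. For $1\le j\le M+1$, define the set of integers
\[
\cB_j=\Big\{n+n':\ 0\le n\le\sum_{i<j}h_i,\quad n'\ge0,\quad\dist(n'\theta,\Sigma_m)\le\sum_{i\ge j}|\delta_i|\Big\},
\]
and let $\cB(\bh)=\cB_1\cup\dots\cup\cB_{M+1}$.

\begin{proposition}\label{prop:diff}
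There is a step function $\psi$, satisfying $\psi^\chi=P_m(\phi_1^\chi,\dots,\phi_s^\chi)$ for all $\chi\in\cX$, such that the following hold for every $\bh$ and every $N\ge0$.
\begin{itemize}
\item[(a)] If $N\notin\cB(\bh)$, then $c_\bh(N)=\Gamma(\bh)\,\psi(N\theta)$.
\item[(b)] If $N\le2X$, then $c_\bh(N)=O\big(\prod_{j=m}^M(h_j+K_X(|\delta_j|))\big)$, with an implied constant depending only on $P$ and the $\phi_i$.
\end{itemize}
\end{proposition}

We first consider one step function $\phi$ whose discontinuities lie in $\Sigma$. Put $f=f_\phi$ and $D_i=1-z^{h_i}$. Then $D_if=V_i+H_i$, where
\[
V_i=\sum_{0\le n<h_i}\phi(n\theta)z^n,\qquad
H_i=\sum_{n\ge h_i}\big(\phi(n\theta)-\phi(n\theta-\delta_i)\big)z^n.
\]
Every exponent $n$ occurring in $H_i$ satisfies $\dist(n\theta,\Sigma)\le|\delta_i|$. The next lemma measures how far the prefixes of lengths $h_i$ and $h_j$ are from commuting.

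\begin{lemma}\label{lem:commutator}
One can write $D_iV_j-D_jV_i=\sum_{\alpha\in\Sigma}\partial\phi(\alpha)Z_{ij,\alpha}$, where $Z_{ij,\alpha}$ is a polynomial of degree less than $h_i+h_j$, all its exponents $n$ satisfy $\|n\theta-\alpha\|\le|\delta_i|+|\delta_j|$, and
\[
Z_{ij,\alpha}(1)=h_j\delta_i-h_i\delta_j.
\]
\end{lemma}

\begin{proof}
The polynomial $D_iV_j-D_jV_i$ has degree less than $h_i+h_j$, and it equals $D_jH_i-D_iH_j$. The series $z^{h_j}H_i$ and $z^{h_i}H_j$ are divisible by $z^{h_i+h_j}$. So our polynomial is the truncation of $H_i-H_j$ to the degrees less than $h_i+h_j$.

Represent the elements of $\Sigma$ by real numbers. Comparing jumps shows that $\phi(y)$ and $\sum_\alpha\partial\phi(\alpha)\lfloor y-\alpha\rfloor$ differ by a constant on $\R$. Hence $H_i=\sum_\alpha\partial\phi(\alpha)\sum_{n\ge h_i}u_{i,\alpha}(n)z^n$, with
\[
u_{i,\alpha}(n)=\lfloor n\theta-\alpha\rfloor-\lfloor n\theta-\delta_i-\alpha\rfloor
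=\lfloor n\theta-\alpha\rfloor-\lfloor(n-h_i)\theta-\alpha\rfloor-p_i.
\]
The first expression vanishes unless $\|n\theta-\alpha\|\le|\delta_i|$. We may therefore take
\[
Z_{ij,\alpha}=\sum_{h_i\le n<h_i+h_j}u_{i,\alpha}(n)z^n-\sum_{h_j\le n<h_i+h_j}u_{j,\alpha}(n)z^n.
\]
With $U(h)=\sum_{0\le n<h}\lfloor n\theta-\alpha\rfloor$, the second expression gives
\[
\sum_{h_i\le n<h_i+h_j}u_{i,\alpha}(n)=U(h_i+h_j)-U(h_i)-U(h_j)-h_jp_i.
\]
Subtracting the same formula with $i$ and $j$ exchanged yields $Z_{ij,\alpha}(1)=h_ip_j-h_jp_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
Every homogeneous polynomial over $\Q$ is a rational linear combination of powers of rational linear forms. By linearity, it suffices to treat $F=f^d$ for $0\le d\le m$, with $f=f_\phi$ as above. For $d<m$ we take $\psi=0$. For $d=m$ we take
\[
\psi(y)=\sum_{\alpha_1,\dots,\alpha_{m-1}\in\Sigma}\partial\phi(\alpha_1)\cdots\partial\phi(\alpha_{m-1})\,\phi(y-\alpha_1-\dots-\alpha_{m-1}).
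\]
Then $\partial\psi$ is the $m$-fold convolution of $\partial\phi$, so $\psi^\chi=(\phi^\chi)^m$.

(a) In Proposition \ref{prop:identity}, substitute $x=f$ and $r_i=V_i/D_i$, so that $x-r_i=H_i/D_i$. Then multiply by $D_1\cdots D_M$. A polynomial $W_{I,J}$ with $I<J$ and $|J|\le m$ becomes
\[
\prod_{i\in I}V_i\,\prod_{i\in J}H_i\prod_{i\notin I\cup J}D_i.
\]
Choose $j\in\{1,\dots,M+1\}$ with $I\subset\{1,\dots,j-1\}$ and $J\subset\{j,\dots,M\}$. The factors of index less than $j$ form a polynomial of degree at most $\sum_{i<j}h_i$. Every exponent $n'$ in the product of the remaining factors satisfies $\dist(n'\theta,\Sigma_m)\le\sum_{i\ge j}|\delta_i|$, since $|J|\le m$, $0\in\Sigma$, and $\|h_i\theta\|=|\delta_i|$. The whole product is thus supported in $\cB_j$. This proves (a) for $d<m$.

For $d=m$, it remains to compute the coefficient of $z^N$ in
\begin{equation}\label{eq:mainterm}
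f\cdot\prod_{\{i<j\}\in\pi}(D_iV_j-D_jV_i)
\end{equation}
for a perfect matching $\pi$. Since $N\notin\cB_{M+1}\cup\cB_1$, we have $N>\sum_ih_i$ and $\dist(N\theta,\Sigma_m)>\delta$, where $\delta=\sum_i|\delta_i|$. Expand \eqref{eq:mainterm} by Lemma \ref{lem:commutator}, assigning elements $\alpha_1,\dots,\alpha_{m-1}$ of $\Sigma$ to the pairs. Let $\alpha$ be their sum, and let $Z$ be the corresponding product of polynomials $Z_{ij,\alpha_l}$. Each exponent $n$ of $Z$ satisfies $n<N$ and $\|n\theta-\alpha\|\le\delta$. The closed arc of radius $\delta$ about $N\theta-\alpha$ does not meet $\Sigma$, so $\phi((N-n)\theta)=\phi(N\theta-\alpha)$. The coefficient of $z^N$ in $fZ$ is therefore $Z(1)\phi(N\theta-\alpha)$.

Summing over the assignments, we find that the coefficient of $z^N$ in \eqref{eq:mainterm} is
\[
\psi(N\theta)\prod_{\{i<j\}\in\pi}(h_j\delta_i-h_i\delta_j).
\]
Now (a) follows from \eqref{eq:Gamma}.

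(b) The case $d=0$ is clear. For $d\ge1$, pair $d-1$ copies of $f$ with $d-1$ of the $m-1$ factors $D_m,\dots,D_M$. Each series $D_jf=V_j+H_j$ has bounded coefficients, and at most $h_j+2|\Sigma|K_X(|\delta_j|)$ of those of degree at most $2X$ are nonzero. The product of the last copy of $f$ with the unused $D_i$ has bounded coefficients. The estimate follows.
\end{proof}

\section{Third step: the choice of the shifts}\label{sec:shifts}

We need many tuples $\bh$ for which $\cB(\bh)$ has small density in $[1,X]$. We also need $\Gamma(\bh)$ to stay bounded as $X$ grows, while taking many different values. The next proposition achieves this for every irrational $\theta$. It is important that $C$ does not depend on $L$.

\begin{proposition}\label{prop:shifts}
Let $A\ge2$ be an integer, and let $\eps>0$ satisfy $\eps\sum_I|g_I|\le1/2$. There is a constant $C$, depending only on $m$, $G$, $A$ and $\eps$, with the following property.

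For each integer $L\ge2$ and all sufficiently large $X$, there exist an integer $Q\le X$, which tends to infinity with $X$, and sets of integers $\cF_1,\dots,\cF_M\subset[0,\eps X]$, with $|\cF_1|=L$ and $|\cF_2|=\dots=|\cF_M|=A$, such that the following hold whenever each $h_i$ is a difference of $\cF_i$.
\begin{itemize}
\item[(a)] $h_iK_X(|\delta_j|)\le\eps X$ for all $i<j$.
\item[(b)] $K_X(|\delta_j|)\le CLX/Q$ for all $j$. For $j\ge m$, also $K_X(|\delta_j|)\le C$ and $h_j\le CQ$.
\item[(c)] $|\Gamma(\bh)|\le CL$. For fixed $h_2,\dots,h_M$, each value of $\Gamma(\bh)$ arises from at most $C$ values of $h_1$.
\end{itemize}
\end{proposition}

The sets $\cF_m,\dots,\cF_M$ will consist of multiples of denominators of convergents, which we select first.

\begin{lemma}\label{lem:scales}
Let $0<\kappa<1$. For all large $X$ there are indices $k_m\le\dots\le k_M$ such that
\[
q_{k_M}\le\kappa X,\qquad q_{k_m+1}>\kappa^{m-1}X,\qquad q_{k_M}\le\kappa^{-m}q_{k_m},
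\]
and $q_{k_i}\le\kappa\,q_{k_j+1}$ for $m\le i<j\le M$.
\end{lemma}

\begin{proof}
Define $k_j$ by $q_{k_j}\le\kappa^{M+1-j}X<q_{k_j+1}$. All the conditions hold, except perhaps $q_{k_M}\le\kappa^{-m}q_{k_m}$. This one holds too if $q_{k_m}\ge\kappa^mX$. Otherwise $q_{k_m}<\kappa^mX<\kappa\,q_{k_m+1}$, and we replace every $k_j$ by $k_m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shifts}]
In this proof, implied constants depend only on $m$, $G$, $A$ and $\eps$. Apply Lemma \ref{lem:scales} with $\kappa=\eps/(9A^2)$, and put $Q=q_{k_m}$. Then $Q\le\kappa X$, and $Q\to\infty$ because $q_{k_m+1}>\kappa^{m-1}X$.

For $j\ge m$, let $\cF_j=\{0,q_{k_j},\dots,(A-1)q_{k_j}\}$. By \eqref{eq:cf}, its differences satisfy
\begin{equation}\label{eq:long}
Q\le h_j\le Aq_{k_j}=O(Q),\qquad|\delta_j|\le\frac A{q_{k_j+1}}\le\frac AQ.
\end{equation}
Put $\beta_i=\kappa^{m-i}$ for $i<m$, and $\beta_i=1$ for $i\ge m$. Put $A_1=L$, and $A_i=A$ for $i\ge2$. Let $i<m$, and take $X$ so large that $A_i<\beta_iQ$. Averaging over all arcs of length $A_i/(\beta_iQ)$, we find one that contains $a\theta$ for at least $A_i$ integers $a\in[0,\beta_iQ]$. Let $\cF_i$ consist of $A_i$ of these integers. By \eqref{eq:cf}, its differences satisfy
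\begin{equation}\label{eq:short}
h_i\le\beta_iQ<Q,\qquad\frac1{2Q}\le|\delta_i|\le\frac{A_i}{\beta_iQ}.
\end{equation}
All these sets lie in $[0,\eps X]$.

We apply \eqref{eq:count} first with $q_k=Q$, and then with $k=k_j+1$. This gives
\begin{align}
K_X(|\delta_j|)&\le\frac{9A_jX}{\beta_jQ}&&(1\le j\le M),\label{eq:K1}\\
K_X(|\delta_j|)&\le3A\Big(\frac{2X}{q_{k_j+1}}+1\Big)=O(1)&&(m\le j\le M).\label{eq:K2}
\end{align}
Together with \eqref{eq:long}, these bounds prove (b).

Let $i<j$. If $i<m$, then $\beta_i\le\kappa\beta_j$, and \eqref{eq:K1} gives $h_iK_X(|\delta_j|)\le9A\kappa X$. If $i\ge m$, then \eqref{eq:K2} and Lemma \ref{lem:scales} give $h_iK_X(|\delta_j|)\le3A^2(2\kappa X+\kappa X)$. This proves (a).

For (c), fix $h_2,\dots,h_M$. By \eqref{eq:Gamma}, we have $\Gamma(\bh)=\lambda h_1+\mu\delta_1$, where
\[
\lambda=\sum_{I\ni1}g_I\prod_{i\in I,\ i\ne1}h_i\ \prod_{i\notin I}\delta_i,\qquad
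\mu=\sum_{I\not\ni1}g_I\prod_{i\in I}h_i\prod_{i\notin I,\ i\ne1}\delta_i.
\]
Each set $I$ and its complement have $m-1$ elements. For $i\ge2$ we have $h_i=O(Q)$ and $\delta_i=O(1/Q)$. Hence $\lambda=O(1/Q)$ and $\mu=O(Q)$, and \eqref{eq:short} gives $\Gamma(\bh)=O(L)$.

The term of $\mu$ with $I=\{m,\dots,M\}$ has $g_I=1$, so its modulus is at least $Q^{m-1}(2Q)^{2-m}$. Any other set $I$ in the sum is obtained from this one by exchanging some indices $j\ge m$ for equally many indices $i<m$. Each exchange multiplies the modulus of the product by
\[
\frac{h_i|\delta_j|}{h_j|\delta_i|}\le2A\kappa\le\eps.
\]
Since $\eps\sum_I|g_I|\le1/2$, it follows that $|\mu|\ge2^{1-m}Q$. As $\lambda h_1=O(1)$, the value of $\Gamma(\bh)$ confines $\delta_1$ to an interval of length $O(1/Q)$. The points $h_1\theta$ with $0<h_1<Q$ are $1/(2Q)$-separated in $\T$, so only $O(1)$ values of $h_1$ are possible.
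\end{proof}

\section{Proofs of the main results}\label{sec:proof}

Assume the hypotheses of Theorem \ref{thm:general}. Let $F$ be as in \eqref{eq:F}, and let $\psi$ be given by Proposition \ref{prop:diff}. The coefficients $c(n)$ have bounded denominators. By Wall's theorem we may multiply $P$ and $\psi$ by a positive integer, and so assume that $c(n)$ and $\psi$ are integer-valued.

Let $\nu$ be the image of Lebesgue measure under $E_\psi\bmod1$. By \eqref{eq:hyp} and Lemma \ref{lem:atoms}(a), it has no atoms. Put $c(n)=0$ for $n<0$, and
\[
T(N)=\sum_{l\ge0}c(N+l)b^{-l}\qquad(N\in\Z).
\]
The series converges because $c(n)=O(n^{m-1})$. For $N\ge0$ we have
\begin{equation}\label{eq:T}
T(N)\equiv b^NF(1/b)\pmod1,\qquad
\Delta_\bh T(N)=\sum_{l\ge0}c_\bh(N+l)b^{-l},
\end{equation}
where $\Delta_\bh=\Delta_{h_1}\cdots\Delta_{h_M}$.

\begin{lemma}\label{lem:fourier}
There is a constant $C_0$, depending only on $m$ and $|\Sigma|$, with the following property. Fix $t\in\Z$, and fix $A$, $\eps$ and $L$ as in Proposition \ref{prop:shifts}. Then, as $X\to\infty$,
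\[
|S_X(t\Delta_\bh T)|\le|\widehat\nu(t\Gamma(\bh))|+C_0\eps+o(1),
\]
uniformly over all $\bh$ such that each $h_i$ is a difference of $\cF_i$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\sqrt Q\rceil$. Call $N\in[1,X]$ \emph{bad} if $N+l\in\cB(\bh)$ for some $l$ with $0\le l<\ell$.

Let $j\le M$. The set of points within $\sum_{i\ge j}|\delta_i|$ of $\Sigma_m$ is covered by $2M|\Sigma_m|$ arcs of length $\max_{i\ge j}|\delta_i|$. So the number of bad integers arising from $\cB_j$ is at most
\[
2M|\Sigma_m|\Big(\ell+\sum_{i<j}h_i\Big)\max_{i\ge j}K_X(|\delta_i|).
\]
The number arising from $\cB_{M+1}$ is at most $|\Sigma_m|(\ell+M\eps X)$. By Proposition \ref{prop:shifts}(a) and (b), and since $\ell/Q\to0$, there are at most $\frac12C_0\eps X+o(X)$ bad integers, for a suitable $C_0$.

Suppose that $N$ is not bad. By \eqref{eq:T} and Proposition \ref{prop:diff}(a),
\[
\Delta_\bh T(N)-\Gamma(\bh)E_\psi(N\theta)
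=\sum_{l\ge\ell}\big(c_\bh(N+l)-\Gamma(\bh)\psi((N+l)\theta)\big)b^{-l}.
\]
For $l\le X$, Propositions \ref{prop:diff}(b) and \ref{prop:shifts}(b) give $c_\bh(N+l)=O(Q^{m-1})$. For $l>X$, the bound on $c(n)$ gives $c_\bh(N+l)=O(l^{m-1})$. Moreover $|\Gamma(\bh)|\le CL$. The right side is thus $O(Q^{m-1}b^{-\ell}+X^{m-1}b^{-X})=o(1)$. Consequently
\[
\Big|S_X(t\Delta_\bh T)-\frac1X\sum_{N=1}^Xe\big(t\Gamma(\bh)E_\psi(N\theta)\big)\Big|\le C_0\eps+o(1).
\]
For each fixed integer $n$, the mean of $e(nE_\psi(N\theta))$ tends to $\widehat\nu(n)$, because $(N\theta)$ is uniformly distributed and $E_\psi$ is Riemann integrable. Finally, $t\Gamma(\bh)$ lies in a finite set of integers that does not depend on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By \eqref{eq:T} and Weyl's criterion, we must show that $S_X(tT)\to0$ for every integer $t\ne0$. Suppose instead that $|S_X(tT)|\ge\eta$ for infinitely many $X$, where $0<\eta<1$. Put $\gamma=(\eta/2)^{2^{M-1}}$.

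We choose the parameters in the following order. First take an integer $A\ge4/\gamma^2$. Then take $\eps>0$ with $(6+C_0)\eps\le\gamma^2/4$ and $\eps\sum_I|g_I|\le1/2$. These choices determine the constant $C$ of Proposition \ref{prop:shifts}. Lastly, by \eqref{eq:wiener}, take $L$ so large that
\begin{equation}\label{eq:L}
\frac1L+\frac{2C}L\sum_{|n|\le CL}|\widehat\nu(tn)|\le\frac{\gamma^2}4.
\end{equation}
Let $X$ be large with $|S_X(tT)|\ge\eta$, and let $\cF_1,\dots,\cF_M$ be given by Proposition \ref{prop:shifts}.

We have $1/A+6\eps\le\gamma^2/2$. So if $i\ge2$ and $|S_X(u)|\ge\gamma$, Lemma \ref{lem:vdc} provides a difference $h_i$ of $\cF_i$ with $|S_X(\Delta_{h_i}u)|\ge|S_X(u)|^2/2$. Apply this for $i=2,\dots,M$, starting from $tT$. After $k$ steps the lower bound is $2(\eta/2)^{2^k}\ge\gamma$. We obtain $h_2,\dots,h_M$ such that
\[
|S_X(u)|\ge\gamma,\qquad\text{where }u=t\Delta_{h_2}\cdots\Delta_{h_M}T.
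\]
Now apply Lemma \ref{lem:vdc} to $u$ and $\cF_1$, and then Lemma \ref{lem:fourier}. This gives
\[
\gamma^2\le\frac1L+(6+C_0)\eps+\frac2{L^2}\sum_{\substack{a,a'\in\cF_1\\a<a'}}\big|\widehat\nu\big(t\Gamma(a'-a,h_2,\dots,h_M)\big)\big|+o(1).
\]
For each $a$, Proposition \ref{prop:shifts}(c) bounds the sum over $a'$ by $C\sum_{|n|\le CL}|\widehat\nu(tn)|$. By \eqref{eq:L} we conclude that $\gamma^2\le\gamma^2/2+o(1)$, which is false for large $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
If $\xi_\phi$ is irrational, Lemma \ref{lem:atoms}(b) gives $\chi\in\cX$ with $\phi^\chi\ne0$. Then \eqref{eq:hyp} holds for every polynomial in one variable of degree at least $2$. This proves Corollary \ref{cor:main}(a).

By \eqref{eq:sturm}, a Sturmian number of slope $\theta$ equals $\xi_\phi$ for
\[
\phi(y)=u+v\big(\lfloor y+\theta+\rho\rfloor-\lfloor y+\rho\rfloor\big),\qquad u,v\in\Q,\quad v\ne0.
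\]
Here the constant $u$ also absorbs the integer part and any change of finitely many digits. The jumps of $\phi$ are $v$ at $-\rho-\theta$ and $-v$ at $-\rho$. Hence $\phi^\chi=v(b-1)\chi(\rho)^{-1}\ne0$ for \emph{every} $\chi\in\cX$. Theorem \ref{thm:general} now gives Theorem \ref{thm:main}. Applied to $P=Y_1\cdots Y_s$, it gives Corollary \ref{cor:main}(b).
\end{proof}

\section{Comments on transcendence and on a problem of Manai}\label{sec:comments}

\subsection{Transcendence}
Suppose that $\xi_\phi$ is an irrational algebraic number, with minimal polynomial $P$. Corollary \ref{cor:main}(a) would then say that $0$ is normal. So every $\xi_\phi$ is rational or transcendental. This conclusion is known. It is due to Ferenczi and Mauduit \cite{FM} for Sturmian numbers, and it follows in general from the work of Adamczewski and Bugeaud \cite{AB}. Those proofs rest on Ridout's theorem and on the $p$-adic Subspace Theorem, whereas the only Diophantine input above is \eqref{eq:cf}.

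\subsection{Numbers all of whose polynomial images are normal}
Manai \cite{ManaiT} calls a number \emph{transcendentally normal} if every nonconstant integer polynomial in it is normal in all bases. He constructs such a number by a covering argument whose running time is at least exponential, and he asks for a polynomial-time algorithm. For one fixed base $b$, Theorem \ref{thm:main} gives an example in closed form:
\[
\Big(\sum_{n\ge1}\lfloor n\sqrt2\rfloor\,b^{-n}\Big)^2.
\]
Every nonconstant rational polynomial in this number is normal in base $b$, and the number can be computed to $N$ places in time polynomial in $N$. We do not settle Manai's problem for all bases simultaneously.

\subsection{Remaining questions}
Our argument gives no information on the expansion of a Sturmian number in a multiplicatively independent base, nor on the expansion of its reciprocal. It also leaves open whether the product of two Sturmian numbers with unrelated slopes is always normal.

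\end{document}
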